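\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{crr}{Corollary}
\newtheorem*{thmi}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{definition}[lemma]{Definition}

\def\Cb{\overline{\mathbf{C}}}
\def\D{\mathbf{D}}
\def\T{\mathbf{T}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\UU{\mathcal{U}}
\def\VV{\mathcal{V}}
\def\DD{\mathcal{D}}
\def\EE{\mathcal{E}}
\def\ol{\overline}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\begin{document}
\title{\bf Fatou components of rational maps whose closure does not separate the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bounded attracting and parabolic Fatou components of polynomials are Jordan domains. The known proofs use puzzles, which are not available for a general rational map. In this article we prove that a periodic attracting or parabolic Fatou component of an arbitrary rational map is a Jordan domain if and only if the complement of its closure is connected and non-empty. Nothing is assumed about the critical orbits. The proof rests on a criterion for a continuum to be a point, which comes from the Gauss--Bonnet formula and a length--area argument. The same criterion extends Yoccoz' theorem to rational maps with a totally disconnected postcritical set. If such a map has no indifferent cycle and is not solenoidal, then its Julia set is locally connected as soon as it is connected, and it carries no invariant line field unless the map is a Latt\`es example.
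\end{abstract}

\section*{Introduction}

In~\cite{Ro2} Roesch described the parameter plane of the polynomials $z^{d-1}(z+\frac{da}{d-1})$. Her description is modelled on a dynamical theorem, due to Faught and to herself~\cite{F,Ro1}: the components of the basin of $0$ are Jordan domains. Roesch and Yin~\cite{RY} extended this theorem to the bounded attracting and parabolic Fatou components of all polynomials. Larger polynomial parameter spaces were then treated in~\cite{W,CWY}.

For rational maps the statement is false in general. The boundary of a basin can be pinched, and it can fail to be locally connected; see Dezotti and Roesch~\cite{DR}, who ask when this happens. Positive results are known under finiteness assumptions on the critical orbits~\cite{Pi}, and in families where a puzzle has been built by hand, such as Newton maps~\cite{Ro3,WYZ} and McMullen maps~\cite{QWY}. Our goal is to do without the puzzle.

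Throughout the article $f$ is a rational map of degree $d\ge2$ and $J$ is its Julia set.

\subsection*{Boundary of attracting and parabolic basins}

\begin{thm}\label{t:jordan}
Let $B$ be an attracting or parabolic Fatou component with $f(B)=B$. The following are equivalent:
\begin{enumerate}
\item $B$ is a Jordan domain;
\item $\Cb\setminus\ol B$ is connected and non-empty;
\item some component of $\Cb\setminus\ol B$ contains a point together with all its preimages by~$f$.
\end{enumerate}
\end{thm}

The first two conditions do not mention $f$, so they are equivalent for every periodic attracting or parabolic component. The third one is the easiest to check: it asks for a connected set that joins at most $d+1$ points and avoids $\ol B$. The critical points may be recurrent, of any order, and located anywhere. The map may have Siegel disks, Cremer points or Herman rings elsewhere.

\begin{crr}\label{c:inv}
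If $f$ has a completely invariant Fatou component, then every other periodic attracting or parabolic Fatou component is a Jordan domain.
\end{crr}

For polynomials this is the theorem of Roesch and Yin. Our proof does not use their result.

\begin{crr}\label{c:cremer}
Under the conditions of Theorem~\ref{t:jordan}, every periodic point on $\partial B$ is repelling or parabolic.
\end{crr}

For polynomials this goes back to Goldberg and Milnor~\cite{GM}.

\subsection*{Maps with a totally disconnected postcritical set}

Let $Q$ be the closure of the union of the forward orbits of the critical points that lie in $J$, these points included. An orbit $(x_t)_{t\ge0}$ is \emph{$\eta$-periodic} if there is $p\ge1$ such that $\dist(x_s,x_t)<\eta$ whenever $s\equiv t \pmod p$. We say that $f$ is \emph{solenoidal} if $Q$ contains an infinite $\eta$-periodic orbit for every $\eta>0$. This is a topological counterpart of infinite renormalizability. For instance, $f$ is not solenoidal if each critical orbit in $J$ either is finite or accumulates exactly on a minimal Cantor set that is not an adding machine.

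\begin{thm}\label{t:yoccoz}
Assume that $f$ has no indifferent cycle, that $Q$ is totally disconnected and that $f$ is not solenoidal. Then:
\begin{enumerate}
\item there are finite unions of Jordan domains $\UU\Subset\VV$ such that $f$ maps each component of $\UU$ properly onto a component of $\VV$, and such that the non-escaping set of $f\colon\UU\to\VV$ is totally disconnected and contains~$Q$;
\item $J$ carries no invariant line field, unless $f$ is a flexible Latt\`es map;
\item if $J$ is connected, it is locally connected.
\end{enumerate}
\end{thm}

Statements of this kind are known for polynomials~\cite{H,KvS}, for rational maps with a Cantor Julia set~\cite{YZ} and for Newton maps~\cite{DS}. In all these cases the puzzle is the starting point. Here it is the first conclusion, and the Julia set may be a Sierpi\'nski carpet or the whole sphere.

\begin{crr}\label{c:stable}
If a structurally stable rational map is not hyperbolic, then it is solenoidal or the set $Q$ contains a non-trivial continuum.
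\end{crr}

\subsection*{A criterion for a continuum to be a point}

By a \emph{disk} we mean a simply connected domain of $\Cb$. Distances are spherical.

\begin{defi}
A \emph{$\delta$-chain} is a finite or infinite sequence of pairs $(Y_j,W_j)$, where $Y_j$ is a continuum and $W_j$ is a disk, such that for every $j$:
\begin{itemize}
\item $f(Y_j)\subset Y_{j+1}$, and $W_j$ contains the $\delta$-neighbourhood of $Y_j$;
\item each of the sets $W_j$ and $f(W_j)\cup W_{j+1}$ omits a round disk of radius $\delta$.
\end{itemize}
An infinite chain $(Y_j,W_j)_{j\ge0}$ is \emph{aperiodic} if there is $N_0$ with the following property. For all $N\ge N_0$ and $j\ge0$ there is $n\ge j+N$ such that, for each $s$ with $j\le s<n$,
$$W_{s+\tau}\cap W_{n+\tau}=\emptyset\quad\text{for some }\tau\text{ with }0\le\tau\le 3N/2.$$
\end{defi}

In words, the itinerary read at time $n$ has not occurred since time $j$. No Markov property is required of the disks $W_j$.

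\begin{thm}\label{t:point}
If $(Y_j,W_j)_{j\ge0}$ is an aperiodic $\delta$-chain and every $Y_j$ lies in $J$, then $Y_0$ is a point.
\end{thm}

For puzzle pieces, the corresponding fact is the main step in~\cite{RY} and in the proofs of the Branner--Hubbard conjecture~\cite{QY,KvS}. There it is obtained from the enhanced nest of Kozlovski, Shen and van Strien~\cite{KSS} and the Covering Lemma of Kahn and Lyubich~\cite{KL}. We use neither in the proof of Theorems~\ref{t:jordan} and~\ref{t:point}, but we borrow two ideas from these works: a first entry map has bounded degree, and a degeneration at one level should force a much larger one at another level.

The new observation is the following. The complement of the critical values of $f^N$ has hyperbolic area $O(N)$. So among about $N$ disjoint pieces, one has bounded area. In that piece an annulus of modulus $1/w$ contains a curve of hyperbolic length $O(\sqrt w)$, and the unit neighbourhood of this curve gives an annulus of modulus about $1/\sqrt w$.

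We do not treat basins whose closure separates the sphere, nor the parameter counterparts of these results.

\subsection*{Description of the content of the article}

Section~\ref{s:overview} collects the classical tools. In Section~\ref{s:pieces} we attach pieces to a chain and estimate the cost of pulling them back. Section~\ref{s:shrink} contains the proof of Theorem~\ref{t:point} and two sources of aperiodic chains. Theorem~\ref{t:jordan} is proved in Section~\ref{s:jordan} and Theorem~\ref{t:yoccoz} in Section~\ref{s:cantor}. The Appendix gives the proof of an accessibility lemma, following Eremenko and Levin.

\section{Overview of the tools}\label{s:overview}

We refer to~\cite{Mi} for the basic theory of iteration and to~\cite{Po} for prime ends. Unless another metric is specified, areas are spherical, and $\area(\Cb)=4\pi$. A continuum is \emph{full} if its complement is connected.

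\subsection{Capacity}

The energy $\EE(u)=\int|\nabla u|^2$ of a Lipschitz function is the same in all conformal metrics. Let $Y$ be a continuum in a disk $U$. A Lipschitz function $u\colon\Cb\to[0,1]$ is \emph{admissible} for $(Y,U)$ if it equals $1$ on $Y$ and has compact support in $U$. The \emph{capacity} $\capa(Y,U)$ is the infimum of the energies of the admissible functions. The function $(1-2\dist(\cdot,Y)/r)_+$ shows that
\begin{equation}\label{e:trivial}
\capa(Y,U)\le 16\pi/r^2\quad\text{if $U$ contains the $r$-neighbourhood of $Y$.}
\end{equation}
The converse is Teichm\"uller's estimate for ring domains~\cite{A}.

\begin{lemma}\label{l:teich}
For all $\epsilon,C>0$ there is $r>0$ such that, if $Y$ and $\Cb\setminus U$ have diameter at least $\epsilon$ and $\capa(Y,U)\le C$, then $U$ contains the $r$-neighbourhood of $Y$.
\end{lemma}

\subsection{Hyperbolic metrics}

By the Gauss--Bonnet formula, the complement of a finite set $V$ of at least three points has hyperbolic area $2\pi(\#V-2)$. We fix once and for all a repelling cycle $Z$ of $f$ with at least three points.

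\begin{lemma}\label{l:small}
For every $\delta>0$ there are an integer $T$ and a number $\delta_1\in(0,\delta/2)$ with the following property. A path of hyperbolic length at most $1$ in $\Cb\setminus f^{-T}(Z)$ that starts within distance $\delta_1$ of $J$ has spherical diameter less than $\delta/2$.
\end{lemma}

\begin{proof}
Otherwise there are universal coverings $\pi_T\colon\D\to\Cb\setminus f^{-T}(Z)$ such that $\dist(\pi_T(0),J)\to0$, while the image of the hyperbolic unit ball about $0$ has diameter at least $\delta/2$. These maps omit $Z$, so a subsequence converges. The limit is not constant, hence its image is an open set that meets $J$. This set contains a point of $f^{-T_0}(Z)$ for some $T_0$. But $\pi_T$ omits that point for $T\ge T_0$, which contradicts Hurwitz' theorem.
\end{proof}

\begin{lemma}\label{l:tube}
Let $\sigma$ be a continuum of length (one-dimensional Hausdorff measure) at most $\lambda$ in a hyperbolic surface. The unit neighbourhood of $\sigma$ has hyperbolic area at most $20(2\lambda+1)$.
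\end{lemma}

\begin{proof}
Take a maximal $1$-separated subset of $\sigma$. If it has more than one point, the balls of radius $1/2$ about its points are disjoint, and each contains a part of $\sigma$ of length at least $1/2$. So it has at most $2\lambda+1$ points. The balls of radius $2$ about them cover the unit neighbourhood, and each has area at most $2\pi(\cosh2-1)<20$.
\end{proof}

\subsection{Accessibility of repelling points}

The next lemma is proved in the Appendix.

\begin{lemma}\label{l:access}
Let $K$ be a non-trivial full continuum, $X=\Cb\setminus K$, and let $G$ be a Green function of $X$. Let $g$ be a univalent germ that fixes a point $x\in\partial K$, with $|g'(x)|<1$. Assume that there is $C\ge1$ such that $g(z)\in X$ and $G(g(z))\ge G(z)/C$ for all $z\in X$ near $x$. Then there is a curve in $X$ that lands at $x$ and is mapped into itself by an iterate of $g$.
\end{lemma}

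\section{Chains and pieces}\label{s:pieces}

Let $(Y_j,W_j)$ be a $\delta$-chain.

\begin{definition}
The \emph{piece} $P_q(j)$ of depth $q$ is the connected component containing $Y_j$ of
$$\{z\mid f^\tau(z)\in W_{j+\tau}\ \text{ for }0\le\tau\le q\}.$$
\end{definition}

Thus $P_0(j)=W_j$, and $P_{q+1}(j)$ is the component of $W_j\cap f^{-1}(P_q(j+1))$ that contains $Y_j$. Unlike puzzle pieces, these sets are truncated at each step, so the map $f\colon P_{q+1}(j)\to P_q(j+1)$ need not be proper.

\begin{lemma}\label{l:disk}
The pieces are disks. If $P_q(j+1)$ contains no critical value, then $f$ is injective on $P_{q+1}(j)$.
\end{lemma}

\begin{proof}
Assume by induction that $P_q(j+1)$ is a disk, so that its complement $E$ is connected. A Jordan curve $\gamma\subset P_{q+1}(j)$ bounds a Jordan domain $D\subset W_j$. The set $E$ is disjoint from $f(\gamma)\supset\partial f(D)$. It is not contained in $f(D)$, because $f(W_j)\cup W_{j+1}\ne\Cb$. Hence $E\cap f(D)=\emptyset$ and $D\subset P_{q+1}(j)$. The second assertion follows, since $f$ is injective on each component of the preimage of a disk without critical values.
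\end{proof}

\begin{proposition}\label{p:pull}
Let $j<n$, $L\ge0$ and $0<\delta_1<\delta$. Put $P^s=P_{n-s+L}(s)$ for $j\le s\le n$. Assume that no point belongs to more than $M$ of the pieces $P^s$, and let $D=d^{(2d-2)M}$. Then:
\begin{enumerate}
\item for each $s$, the map $f^{s-j}\colon P^j\to P^s$ is at most $D$-to-one;
\item there is a function $u$, admissible for $(Y_j,P^j)$, such that
$$\EE(u)\le D\bigl(\capa(Y_n,P^n)+1+4\pi M/\delta_1^2\bigr),$$
and such that $u(z)>0$ implies $\dist(f^\tau(z),Y_{j+\tau})<\delta_1$ for $0\le\tau<n-j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $d_s$ be $d$ if $P^{s+1}$ contains a critical value, and $1$ otherwise. By Lemma~\ref{l:disk}, $f$ is at most $d_s$-to-one on $P^s$. There are at most $2d-2$ critical values, each lying in at most $M$ pieces. So $\prod d_s\le D$, which proves the first assertion.

Choose $u_n$ admissible for $(Y_n,P^n)$, with energy at most $\capa(Y_n,P^n)+1$. For $s=n-1,\dots,j$ put $\chi_s=(1-\dist(\cdot,Y_s)/\delta_1)_+$ and
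$$u_s=\min(\chi_s,\,u_{s+1}\circ f)\ \text{ on }P^s,\qquad u_s=0\ \text{ elsewhere.}$$
The minimum has compact support in $W_s\cap f^{-1}(P^{s+1})$, and $P^s$ is a component of this open set. So $u_s$ is admissible for $(Y_s,P^s)$. Moreover
$$\EE(u_s)\le d_s\,\EE(u_{s+1})+\area(P^s)/\delta_1^2 .$$
Since $\sum_s\area(P^s)\le4\pi M$, the function $u=u_j$ has the required properties.
\end{proof}

\section{Shrinking of aperiodic chains}\label{s:shrink}

\subsection{The square root inequality}

In this subsection $(Y_j,W_j)_{j\ge0}$ is an aperiodic $\delta$-chain with $Y_j\subset J$ for all $j$. We put
$$\Psi(q)=1+\sup_{j\ge0}\capa(Y_j,P_q(j)).$$
This is a non-decreasing function of $q$. If $\Lambda$ is a Lipschitz constant for $f$, then $P_q(j)$ contains the $\delta\Lambda^{-q}$-neighbourhood of $Y_j$. So by~\eqref{e:trivial},
\begin{equation}\label{e:exp}
\Psi(q)\le1+16\pi\,\delta^{-2}\Lambda^{2q}.
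\end{equation}

\begin{proposition}\label{p:sqrt}
There is $C\ge1$ such that $\Psi(q)\le C\sqrt{\Psi(\lfloor1.9\,q\rfloor)}$ for all large $q$.
\end{proposition}

\begin{proof}
Let $T$ and $\delta_1$ be given by Lemma~\ref{l:small}. The constants $C_i$ below do not depend on $q$ or $j$. Fix $j\ge0$ and a large $q$. Put $N=\lceil1.2\,q\rceil$ and $L=\lfloor3N/2\rfloor$, so that $q\le L\le1.9\,q$. Let $n\ge j+N$ be given by aperiodicity, and let $P^s=P_{n-s+L}(s)$ for $j\le s\le n$.

\medskip\noindent
1. \emph{The pieces $P^s$ are pairwise disjoint.} Suppose that $z\in P^s\cap P^{s'}$ with $s<s'$. Put $y=f^{n-s'}(z)$ and $s''=s+n-s'$, so that $j\le s''<n$. Then $f^\tau(y)\in W_{s''+\tau}\cap W_{n+\tau}$ for all $\tau\le L$, which contradicts the choice of $n$.

So Proposition~\ref{p:pull} applies with $M=1$. It gives a function $u$, admissible for $(Y_j,P^j)$, with $\EE(u)\le C_1\Psi(L)$ and
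\begin{equation}\label{e:near}
u(z)>0\ \Longrightarrow\ \dist(f^\tau(z),Y_{j+\tau})<\delta_1\quad\text{for }0\le\tau\le q.
\end{equation}

\medskip\noindent
2. \emph{The piece $P^j$ has bounded area in a suitable hyperbolic metric.} Let $V$ be the union of $Z$ and the set of critical values of $f^N$. It has at most $\#Z+(2d-2)N$ points, so $\Cb\setminus V$ has hyperbolic area at most $C_2q$. There are at least $q/10$ integers $k$ with $q+T\le k\le N$, and the corresponding pieces $P^{j+k}$ are disjoint. For one of these $k$, the piece $P^{j+k}$ has hyperbolic area at most $10C_2$.

Put $\Omega=f^{-k}(\Cb\setminus V)$. Since $V$ contains the critical values of $f^k$, the map $f^k\colon\Omega\to\Cb\setminus V$ is a covering, hence a local isometry. It has bounded multiplicity on $P^j$ by Proposition~\ref{p:pull}. Therefore $P^j\cap\Omega$ has area at most $C_3$ in the hyperbolic metric of $\Omega$. From now on hyperbolic lengths and areas refer to $\Omega$.

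\medskip\noindent
3. \emph{A short continuum surrounds $Y_j$.} By the coarea formula and the Cauchy--Schwarz inequality,
$$\int_0^1\operatorname{length}\bigl(\{u=y\}\cap\Omega\bigr)\,dy\le\sqrt{C_3\,\EE(u)}\le\lambda,\qquad\text{where }\lambda=\sqrt{C_1C_3\Psi(L)}.$$
Choose $y\in(0,1)$ such that the level set $\{u=y\}$ avoids the finite set $\Cb\setminus\Omega$ and has length at most $\lambda$. This level set separates the connected sets $Y_j$ and $\Cb\setminus P^j$. If a compact subset of the sphere separates two points, then so does one of its components. Hence some component $\sigma$ of $\{u=y\}$ separates $Y_j$ from $\Cb\setminus P^j$.

\medskip\noindent
4. \emph{A better admissible function.} Let $O$ be the component of $\Cb\setminus\sigma$ that contains $\Cb\setminus P^j$. Define
$$w=1\ \text{ on }\Cb\setminus O,\qquad w=\bigl(1-\dist_\Omega(\cdot,\sigma)\bigr)_+\ \text{ on }O.$$
The closed unit neighbourhood $\Sigma$ of $\sigma$ is compact in $\Omega$. So $w$ is a Lipschitz function on the sphere. It equals $1$ on $Y_j$, and its support is the connected set $(\Cb\setminus O)\cup\Sigma$.

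We claim that this support lies in $P_q(j)$. First, $\Cb\setminus O\subset P^j\subset P_q(j)$. Next, a point $z\in\Sigma$ is joined to a point $z'\in\sigma$ by a path of length at most $1$. Let $\tau\le q$. Since $\tau+T\le k$ and $f(Z)=Z\subset V$, the map $f^\tau$ sends $\Omega$ into $\Cb\setminus f^{-T}(Z)$. By the Schwarz--Pick lemma the image of the path has length at most $1$ in this surface. By~\eqref{e:near}, $f^\tau(z')$ is within $\delta_1$ of $Y_{j+\tau}\subset J$. Lemma~\ref{l:small} now shows that $f^\tau(z)$ is within $\delta$ of $Y_{j+\tau}$, so it lies in $W_{j+\tau}$. This proves the claim.

Thus $w$ is admissible for $(Y_j,P_q(j))$. Its hyperbolic gradient has norm at most $1$ and vanishes outside the unit neighbourhood of $\sigma$. By Lemma~\ref{l:tube},
$$\capa(Y_j,P_q(j))\le\EE(w)\le20(2\lambda+1).$$
Taking the supremum over $j$ gives the proposition.
\end{proof}

\begin{thmi}{\bf\ref{t:point}.}
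If $(Y_j,W_j)_{j\ge0}$ is an aperiodic $\delta$-chain and every $Y_j$ lies in $J$, then $Y_0$ is a point.
\end{thmi}

\begin{proof}
Iterating Proposition~\ref{p:sqrt} gives, for large $q$ and all $i\ge1$,
$$\Psi(q)\le C^2\,\Psi\bigl(\lfloor1.9^{\,i}q\rfloor\bigr)^{2^{-i}}.$$
By~\eqref{e:exp}, the logarithm of the last factor is $O\bigl((1.9/2)^i q\bigr)$, which tends to $0$ as $i\to\infty$. Hence $\Psi\le C^2$.

Suppose that $Y_0$ is not a point. By Lemma~\ref{l:teich}, all the pieces $P_q(0)$ contain a fixed neighbourhood of $Y_0$. On this neighbourhood each iterate $f^q$ takes its values in $W_q$, so it omits a round disk of radius $\delta$. The iterates are therefore normal there, which contradicts $Y_0\subset J$.
\end{proof}

\subsection{Two sources of aperiodicity}

\begin{lemma}\label{l:symbolic}
Assume that the disks of an infinite $\delta$-chain are taken from a finite family of pairwise disjoint disks, and that the sequence $(W_j)$ is not eventually periodic. Then the chain is aperiodic.
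\end{lemma}

\begin{proof}
By the theorem of Morse and Hedlund~\cite{MH}, a sequence that is not eventually periodic contains at least $N+1$ different words of length $N$. Apply this to $(W_s)_{s\ge j}$. One of these words occurs for the first time at a position $n\ge j+N$.
\end{proof}

On the circle we need a metric version of this fact.

\begin{lemma}\label{l:circle}
Let $m\ge2$. There is $N_0$ with the following property. If $(t_s)_{s\ge0}$ is an infinite orbit of $t\mapsto mt$ on $\R/\Z$ and $N\ge N_0$, then there is $n\ge N$ such that $\dist(t_s,t_n)\ge m^{-3N/2}$ for all $s<n$.
\end{lemma}

\begin{proof}
Put $r=m^{-3N/2}$ and $\rho_i=20r(1.1\,m)^i$. For large $N$ we have $\rho_{N+1}<1/N-6r$. Suppose that every $t_n$ with $n\ge N$ is at distance less than $r$ from an earlier point. Let $A_M=\{t_0,\dots,t_M\}$, and call \emph{gaps} the components of its complement. Adding a point at distance less than $r$ from the previous ones does not increase the number of gaps of length at least $r$. So each $A_M$ has at most $N$ such gaps.

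We show by induction on $M\ge N-1$ that $A_M$ lies within $2r$ of $A_{N-1}$. Let $M\ge N$ and assume this for $M-1$. Then $A_M$ lies within $3r$ of $A_{N-1}$, so it has a gap longer than $\rho_{N+1}$. One of the $N+1$ intervals $[\rho_i,\rho_{i+1})$, $0\le i\le N$, contains the length of no gap of $A_M$. Put $\rho=\rho_i$ and remove from the circle all the gaps of length at least $\rho$. These have length at least $1.1\,m\rho$. We call \emph{blocks} the closed arcs, possibly points, that remain.

The points of $A_M$ in a block form a chain with steps less than $\rho$. Their images form a chain with steps less than $m\rho$, and each image is within $r$ of $A_M$. Since $m\rho+2r<1.1\,m\rho$, the image chain cannot cross a removed gap, so it stays within $r$ of a single block. If $\ell$ is the largest length of a block, we obtain $m\ell\le\ell+2r$. Hence $\ell\le2r$. The point of smallest index in a block has index less than $N$, for otherwise an earlier point would lie in the same block. This completes the induction.

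The argument also shows that two points of $A_M$ are at distance at most $2r$ or at least $22mr$. As $M$ is arbitrary, this holds for any two points of the orbit. But an infinite orbit contains two distinct points at distance at most $2r$, and some iterate sends them to two points whose distance lies in $(2r,2mr]$. This is a contradiction.
\end{proof}

\section{Local connectivity of the boundary of a basin}\label{s:jordan}

In this section $B=f(B)$ is an attracting or parabolic Fatou component. We assume that some component $X$ of $\Cb\setminus\ol B$ contains a point $\xi$ and all its preimages. We put $K=\Cb\setminus X$. It is a full continuum that contains $\ol B$.

\subsection{Separation of the impressions}

\begin{lemma}\label{l:K}
We have $f^{-1}(X)\subset X$. The interior of $K$ lies in the Fatou set, $\partial B\subset\partial K$, and $B$ is simply connected.
\end{lemma}

\begin{proof}
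Since $f(\ol B)=\ol B$, a component of $f^{-1}(X)$ is disjoint from $\ol B$. It contains a preimage of $\xi$, so it lies in $X$. Hence $f(K)\subset K$, and the iterates are normal on the interior of $K$. As $\partial B\subset J$, we get $\partial B\subset\partial K$. A Jordan curve in $B$ bounds a domain disjoint from $X$. This domain lies in the Fatou set, hence in $B$.
\end{proof}

In particular the assumption of this section also holds for all the iterates of $f$.

Let $\psi\colon\D\to B$ be a conformal isomorphism. Then $b=\psi^{-1}\circ f\circ\psi$ is a Blaschke product of degree $m\ge2$. It is classical that the Julia set of $b$ is the unit circle $\T$, and that $b|_\T$ is topologically conjugate to $t\mapsto mt$. All the periodic points of $b$ on $\T$ are repelling, except, when $B$ is parabolic, one parabolic fixed point, which is repelling along $\T$ on both sides.

For $\zeta\in\T$ let $I(\zeta)$ be the \emph{impression} of $\zeta$, that is, the cluster set of $\psi$ at $\zeta$. It is a continuum in $\partial B$, and $f(I(\zeta))\subset I(b(\zeta))$. The \emph{ray} $R(\zeta)$ is the image by $\psi$ of the radius that ends at $\zeta$. We shall use the following standard fact:
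\begin{equation}\label{e:bdd}
\begin{minipage}{0.8\textwidth}
if $|z_\nu|\to1$ and the hyperbolic distance in $\D$ from $z_\nu$ to $z'_\nu$ is bounded, then $\dist(\psi(z_\nu),\psi(z'_\nu))\to0$.
\end{minipage}
\end{equation}

If $\zeta$ is a repelling periodic point of $b$, then $R(\zeta)$ lands at a repelling or parabolic periodic point of $f$. Indeed, take a curve that lands at $\zeta$ and is invariant under the local inverse of the return map. By~\eqref{e:bdd}, its image by $\psi$ accumulates only on fixed points of an iterate of $f$, so it lands. The Snail Lemma gives the nature of the landing point, and Lindel\"of's theorem shows that the ray lands there too.

\begin{lemma}\label{l:biaccess}
Two different rays cannot land at the same point. For a dense set of $\zeta\in\T$, the ray $R(\zeta)$ lands at a point that is accessible from $X$.
\end{lemma}

\begin{proof}
Two rays with a common landing point $x$ form a Jordan curve in $K$. The side of this curve that does not contain $X$ lies in the Fatou set. It contains one of the two sectors of $B$ between the rays, so it lies in $B$. All the rays of this sector then land at $x$, which contradicts the theorem of F.~and M.~Riesz.

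Since $f$ has finitely many parabolic points, all but finitely many periodic rays land at repelling points. Let $x$ be such a point and $p$ its period. Let $G$ be the Green function of $X$ with pole at $\xi$. On $f^{-p}(X)\subset X$, the maximum principle bounds $G\circ f^p$ by the sum of the Green functions of $X$ with poles at the points of $f^{-p}(\xi)$, counted with multiplicity. Near $K$ each of these functions is at most a constant times $G$. So the local inverse of $f^p$ at $x$ satisfies the assumptions of Lemma~\ref{l:access}, and $x$ is accessible from $X$.
\end{proof}

\begin{proposition}\label{p:disjoint}
If $\zeta\ne\zeta'$, then $I(\zeta)\cap I(\zeta')=\emptyset$.
\end{proposition}

\begin{proof}
Choose $\alpha$ and $\beta$ in the dense set of Lemma~\ref{l:biaccess}, one in each component of $\T\setminus\{\zeta,\zeta'\}$. The rays $R(\alpha)$ and $R(\beta)$, their landing points, and an arc in $X$ joining these points form a Jordan curve. The two sectors of $B$ between the rays lie on different sides of this curve. So $I(\zeta)\cap I(\zeta')$ is contained in the curve, and therefore in the set of the two landing points. A second choice of $\alpha$ and $\beta$ gives two other points. Hence the intersection is empty.
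\end{proof}

\begin{lemma}\label{l:cover}
Let $E_1,\dots,E_k$ be continua in $K$, each of which meets $\partial B$. There are disks $W^a\supset E_a$ such that $W^a\cap W^{a'}=\emptyset$ whenever $E_a\cap E_{a'}=\emptyset$, and such that some round disk is disjoint from all the sets $W^a$ and $f(W^a)$.
\end{lemma}

\begin{proof}
Let $\hat E_a\subset K$ be the complement of the component of $\Cb\setminus E_a$ that contains $X$. It is a full continuum. The other components of $\Cb\setminus E_a$ lie in the Fatou set by Lemma~\ref{l:K}, so none of them contains an $E_{a'}$. Hence disjoint sets $E_a,E_{a'}$ give disjoint sets $\hat E_a,\hat E_{a'}$. Let $\Delta\subset X$ be a closed round disk. The compact set $\Delta\cup f^{-1}(\Delta)$ lies in $X$. It suffices to take for $W^a$ a small enough disk neighbourhood of $\hat E_a$.
\end{proof}

\subsection{Wandering impressions}

\begin{proposition}\label{p:wander}
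If the orbit of $\zeta$ by $b$ is infinite, then $I(\zeta)$ is a point.
\end{proposition}

\begin{proof}
Identify $\T$ with $\R/\Z$ by the conjugacy, and let $t_j=m^jt_0$ be the orbit of $\zeta$. Cover the circle by finitely many closed arcs $A_a$ of length at most $1/(10m)$. Let $E_a$ be the cluster set of $\psi$ on $A_a$, that is, the union of the impressions of its points. It is a continuum, and disjoint arcs give disjoint continua by Proposition~\ref{p:disjoint}. Let $W^a$ be the disks of Lemma~\ref{l:cover}. For each $j$ choose $a_j$ with $t_j\in A_{a_j}$. Then $(I(t_j),W^{a_j})_{j\ge0}$ is a $\delta$-chain for some $\delta>0$.

Let $N$ be large and $j\ge0$. By Lemma~\ref{l:circle} there is $n\ge j+N$ such that $\dist(t_s,t_n)\ge m^{-3N/2}$ for $j\le s<n$. Distances less than $1/(2m)$ are multiplied by $m$ at each step. So for each such $s$ there is $\tau\le3N/2$ with $\dist(t_{s+\tau},t_{n+\tau})\ge1/(2m)$. The corresponding arcs are disjoint, and so are the corresponding disks. The chain is aperiodic, and Theorem~\ref{t:point} applies.
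\end{proof}

\subsection{Periodic impressions}

\begin{proposition}\label{p:periodic}
If $\zeta$ is periodic for $b$, then $I(\zeta)$ is a point.
\end{proposition}

\begin{proof}
Replacing $f$ by an iterate, we assume that $b(\zeta)=\zeta$. Let $\beta$ be the local inverse of $b$ at $\zeta$. On each side of $\zeta$ take a fundamental arc $[z,b(z)]\subset\T$ close to $\zeta$. Take a thin closed Jordan neighbourhood $\Delta_0^\pm$ of this arc, symmetric with respect to $\T$ and not containing $\zeta$, on a neighbourhood of which $\beta^k\to\zeta$. Put
$$\Delta_k^\pm=\beta^k(\Delta_0^\pm),\qquad S_k^\pm=\ol{\psi(\Delta_k^\pm\cap\D)}.$$
The sets $S_k^\pm$ are continua in $\ol B$ that meet $\partial B$. They satisfy $f(S_{k+1}^\pm)=S_k^\pm$ and $S_{k+1}^\pm\cap S_k^\pm\ne\emptyset$.

\medskip\noindent
1. \emph{The diameter of $S_k^\pm$ tends to $0$.} We drop the sign. Let $\Delta$ be a small closed round disk about $\zeta$, disjoint from $\Delta_0$, and let $k_0$ be such that $\Delta_k\subset\Delta$ for $k\ge k_0$. By Proposition~\ref{p:disjoint} the continuum $E=\ol{\psi(\Delta\cap\D)}$ is disjoint from $S_0$. Lemma~\ref{l:cover}, applied to $S_0$, $E$ and $K$, gives disks $W^0\supset S_0$, $W^1\supset E$ and $W^2\supset K$ with $W^0\cap W^1=\emptyset$. Put
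$$W(0)=W^0,\qquad W(k)=W^2\ \text{ for }0<k<k_0,\qquad W(k)=W^1\ \text{ for }k\ge k_0.$$
For every $k$, the pairs $(S_k,W(k)),\dots,(S_0,W(0))$ form a $\delta$-chain, with $\delta$ independent of $k$. Let $P(i)$ be the piece of depth $i$ around $S_i$. It does not depend on $k\ge i$.

If $z\in P(i)\cap P(i')$ with $i<i'$, then $f^i(z)\in W(0)\cap W(i'-i)$, so $i'-i<k_0$. Thus no point belongs to more than $k_0$ of these pieces. It follows that $\area(P(k))\to0$. It also follows, by Proposition~\ref{p:pull} with $L=0$, that $\capa(S_k,P(k))$ is bounded. If $\diam S_k\ge\epsilon$, then Lemma~\ref{l:teich} shows that $P(k)$ contains a round disk of radius independent of $k$. This can happen only for finitely many $k$.

\medskip\noindent
2. \emph{Every point of $I(\zeta)$ is fixed by $f$.} By the Koebe distortion theorem, there is $c>0$ such that every $z\in\D$ close to $\zeta$ with $1-|z|<c\,|b(z)-z|$ lies in some $\Delta_k^\pm$. Let $z_\nu\to\zeta$ and $\psi(z_\nu)\to y$. After passing to a subsequence, one of two cases occurs.

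In the first case $z_\nu\in\Delta_{k_\nu}^\pm$ with $k_\nu\to\infty$. Then $\psi(z_\nu)$ and $f(\psi(z_\nu))$ lie in $S_{k_\nu}^\pm\cup S_{k_\nu-1}^\pm$, whose diameter tends to $0$. In the second case $|b(z_\nu)-z_\nu|\le(1-|z_\nu|)/c$. Since $1-|b(z)|$ is comparable to $1-|z|$ near $\zeta$, the hyperbolic distance from $z_\nu$ to $b(z_\nu)$ is bounded, and~\eqref{e:bdd} applies. In both cases $f(y)=y$.

The continuum $I(\zeta)$ is therefore finite, so it is a point.
\end{proof}

\begin{thmi}{\bf\ref{t:jordan}.}
For an attracting or parabolic Fatou component $B=f(B)$ the following are equivalent: $B$ is a Jordan domain; $\Cb\setminus\ol B$ is connected and non-empty; some component of $\Cb\setminus\ol B$ contains a point together with all its preimages.
\end{thmi}

\begin{proof}
The first condition implies the second one by the Jordan curve theorem. The second one implies the third one because $f(\ol B)=\ol B$. Assume the third one. If $\zeta$ has a finite orbit, an iterate of $f$ maps the continuum $I(\zeta)$ into the impression of a periodic point, so $I(\zeta)$ is a point by Proposition~\ref{p:periodic}. With Proposition~\ref{p:wander}, all the impressions are points. Hence $\psi$ extends continuously to $\ol\D$. The extension is injective by Proposition~\ref{p:disjoint}.
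\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:inv}]
A completely invariant Fatou component is connected, is disjoint from the closure of every other Fatou component, and contains all the preimages of its points. Apply Theorem~\ref{t:jordan} to an iterate of $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cremer}]
The homeomorphism $\psi$ conjugates $b|_\T$ to $f|_{\partial B}$. So a periodic point of $\partial B$ is either the landing point of the ray of a repelling periodic point of $b$, or the parabolic point that attracts $B$.
\end{proof}

\section{Description of the maps with a totally disconnected postcritical set}\label{s:cantor}

In this section $f$ satisfies the assumptions of Theorem~\ref{t:yoccoz}. If $Q$ is empty, then $f$ is hyperbolic and the theorem is classical, so we assume $Q\ne\emptyset$. There is no Herman ring, since its boundary would lie in $Q$. So every orbit in the Fatou set converges to an attracting cycle.

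\subsection{Construction of a puzzle}

Choose $\eta>0$ so small that:
\begin{itemize}
\item every $\eta$-periodic orbit in $Q$ is finite;
\item if $x$ belongs to one of the finitely many repelling cycles that contain an iterate of a critical point, then $x$ is the only point whose orbit stays within $\eta$ of the orbit of $x$ at all times;
\item the union of a set of diameter less than $\eta$ and the image of another such set always omits a round disk of radius $\eta$.
\end{itemize}
Since $Q$ is totally disconnected, it can be covered by finitely many Jordan domains of diameter less than $\eta$ with disjoint closures. We take these closures disjoint from the attracting cycles and from the critical orbits in the Fatou set. Let $W$ be the union of these domains. Shrinking each of them slightly, we get unions of Jordan domains $W'$ and $W''$ with $Q\subset W''\Subset W'\Subset W$. Put
$$\Lambda=\{z\mid f^\tau(z)\in\ol{W'}\ \text{ for all }\tau\ge0\}.$$

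An orbit that stays in $W$ cannot converge to an attracting cycle, so it lies in $J$. In particular $\Lambda\subset J$, and
\begin{equation}\label{e:noopen}
\text{no non-empty open set has all its iterates in }W.
\end{equation}
It follows that every continuum $Y\subset\Lambda$ is full. Otherwise $\Cb\setminus Y$ would have a component inside $W'$, and by the argument of Lemma~\ref{l:disk} all the iterates of this component would stay in $\ol{W'}$.

\begin{proposition}\label{p:fibres}
The connected component of $\Lambda$ that contains a point $x\in Q$ is reduced to $x$.
\end{proposition}

\begin{proof}
Let $Y_j$ be the component of $\Lambda$ that contains $f^j(x)$, and let $W_j$ be the component of $W$ that contains $Y_j$. These pairs form a $\delta$-chain for some $\delta>0$. If $(W_j)$ is not eventually periodic, then $Y_0$ is a point by Lemma~\ref{l:symbolic} and Theorem~\ref{t:point}.

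Otherwise an iterate of $x$ has an $\eta$-periodic orbit, so $x$ is preperiodic. It is enough to treat the case where $x$ is periodic, of period $p$. It is then repelling.

Suppose that some $Y_j$ contains a critical value $v$. Then $v\in Q$ and its orbit is $\eta$-periodic, so $v$ falls on a repelling cycle. This cycle meets one of the sets $Y_i$, which is a point by the choice of $\eta$. An iterate of $f$ maps $Y_0$ into $Y_i$, so $Y_0$ is a point too.

Suppose now that no $Y_j$ contains a critical value, and that $Y_0$ is not a point. Each $Y_j$ is full, so it has a disk neighbourhood without critical values. Hence $g=f^p$ is univalent near $Y_0$. The set $K=\bigcap_k g^k(Y_0)$ is a full continuum with $x\in K$ and $g(K)=K$. It is not a point, because the iterates of a non-trivial continuum cannot converge to a repelling point.

As in~\cite{PM}, conjugate $g$ by a Riemann map from $\Cb\setminus K$ to $\Cb\setminus\ol\D$. By reflection, the result extends to an analytic diffeomorphism $h$ of the circle. In particular, if $G$ is a Green function of $\Cb\setminus K$, then $G\circ g$ is comparable to $G$ near $K$. By Lemma~\ref{l:access}, a periodic curve in $\Cb\setminus K$ lands at $x$. It corresponds to a curve that lands on the circle, at a periodic point of $h$. No iterate of $h$ is the identity, since $d\ge2$. So $h$ has an attracting or parabolic periodic point that attracts an arc of the circle. This point attracts an open subset of $\Cb\setminus\ol\D$ whose orbit stays as close to the circle as we wish. This contradicts~\eqref{e:noopen}.
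\end{proof}

\begin{proposition}\label{p:box}
There are finite unions of Jordan domains with disjoint closures, $\UU\Subset\VV\subset W'$, such that $Q\subset\UU$ and $\UU$ is the union of the components of $f^{-1}(\VV)$ that meet $Q$.
\end{proposition}

\begin{proof}
Let $O_q=\{z\mid f^\tau(z)\in W'\text{ for }0\le\tau\le q\}$. For $x\in Q$, the closures of the components of $O_q$ that contain $x$ decrease to a continuum in $\Lambda$, hence to $\{x\}$. By compactness there is $q$ such that every component of $O_q$ that meets $Q$ is compactly contained in $W''$.

Choose unions of Jordan domains $W''=W^0\Subset W^1\Subset\dots\Subset W^q=W'$. Let $\VV$ be the union of the components that meet $Q$ of
$$\{z\mid f^\tau(z)\in W^\tau\ \text{ for }0\le\tau\le q\}.$$
These components are finitely many, and they are disks by the argument of Lemma~\ref{l:disk}.

Let $U$ be the component of $f^{-1}(\VV)$ that contains a point $x\in Q$. For $z\in\ol U$ and $1\le\tau\le q$ we have $f^\tau(z)\in\ol{W^{\tau-1}}\subset W^\tau$. The component of $U\cap W'$ that contains $x$ therefore lies in $O_q$, so it is compactly contained in $W^0$. Hence it is the whole of $U$, and $\ol U\subset\VV$. Again $U$ is a disk. Finally we shrink the components of $\VV$ slightly so that they become smooth Jordan domains with disjoint closures, and we define $\UU$ accordingly. Since $\partial\VV$ contains no critical value, the components of $\UU$ are Jordan domains with disjoint closures.
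\end{proof}

The restriction $F=f\colon\UU\to\VV$ is a \emph{complex box mapping}. Its \emph{puzzle pieces} are the components of the sets $F^{-n}(\VV)$, and its non-escaping set is $K(F)=\bigcap_nF^{-n}(\VV)$. We have $Q\subset K(F)\subset\Lambda$. We use the following theorem of Kozlovski and van Strien~\cite{KvS}; see~\cite{CDKvS} for a detailed account.

\begin{thmi}[\cite{KvS,CDKvS}]
Let $F\colon\UU\to\VV$ be a complex box mapping such that $\UU\Subset\VV$ has finitely many components. Assume that all its periodic points are repelling, and that no periodic component of $K(F)$ contains a critical point. Then every component of $K(F)$ is a point, and $K(F)$ carries no invariant line field.
\end{thmi}

These assumptions hold here. The periodic points of $F$ lie in $J$ and are not indifferent. The critical points of $F$ lie in $Q$. By Proposition~\ref{p:fibres} their components are points, and these are not periodic since they lie in $J$.

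\subsection{Rigidity and local connectivity}

\begin{lemma}\label{l:shrink}
There is a finite cover $\DD$ of $J$ by disks such that the largest diameter $\omega(n)$ of a component of $f^{-n}(D)$, for $D\in\DD$, tends to $0$.
\end{lemma}

\begin{proof}
Let $D^*$ be a disk that meets $J$ and is disjoint from the closure of the critical orbits. It is classical that the inverse branches of the iterates on $D^*$ form a normal family whose limits are constant. We take for $\DD$ the components of $\UU$, together with finitely many disks that are compactly contained in such disks $D^*$. Only the components of $\UU$ need an argument.

Let $Z_0,Z_1,\dots,Z_n$ be successive pullbacks of a component $Z_0$ of $\UU$. As long as they stay in $\UU$ they are puzzle pieces. The diameters of the puzzle pieces tend to $0$ uniformly with the depth, because $K(F)$ is totally disconnected. Suppose that $Z_{k+1}$ is the first one that is not in $\UU$. It lies in a component $D^*$ of $f^{-1}(\VV)$ that does not meet $Q$. This component is one of finitely many disks of the kind considered above, and $Z_{k+1}$ lies in the compact set $D^*\cap f^{-1}(\ol\UU)$. If $k$ is large, then $Z_{k+1}$ is small, and $Z_n$ is small by equicontinuity. If $n-k$ is large, then $Z_n$ is small because the limits are constant.
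\end{proof}

\begin{thmi}{\bf\ref{t:yoccoz}.}
Assume that $f$ has no indifferent cycle, that $Q$ is totally disconnected and that $f$ is not solenoidal. Then $Q$ lies in the totally disconnected non-escaping set of a restriction $f\colon\UU\to\VV$ as above; $J$ carries no invariant line field unless $f$ is a flexible Latt\`es map; and $J$ is locally connected if it is connected.
\end{thmi}

\begin{proof}
The first assertion was proved in the previous subsection.

\medskip\noindent
\emph{Line fields.} Suppose that $J$ carries an invariant line field and that $f$ is not a flexible Latt\`es map. By~\cite[Theorem~3.17]{Mc}, the orbit of almost every point of $J$ converges to the postcritical set, hence to $Q$. Such an orbit eventually stays in $\UU$, so it falls in $K(F)$. The line field therefore restricts to an invariant line field on a subset of $K(F)$ of positive area. This is impossible.

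\medskip\noindent
\emph{Local connectivity.} Assume that $J$ is connected, so that the Fatou components are disks. By Whyburn's criterion~\cite{Wh}, it suffices to show that their boundaries are locally connected and that their diameters tend to $0$. Choose $r>0$ such that every set of diameter at most $r$ in the $r$-neighbourhood of $J$ lies in a member of $\DD$.

Let $B$ be a Fatou component of period $p$, on which $f^p$ has degree $m$. Take a Jordan curve in $B$ close to $\partial B$ and a homotopy to its preimage, and lift this homotopy repeatedly. We obtain curves $\Gamma_t\colon[0,\infty)\to B$, depending continuously on $t\in\R/\Z$, with $f^p(\Gamma_t(s+1))=\Gamma_{mt}(s)$. The arcs $\Gamma_t([s,s+1])$ have bounded hyperbolic length and tend to $\partial B$, so their diameters tend to $0$ uniformly.

Choose $n_0$ with $\omega(pn_0)\le r/2$. Then choose $s_0$ such that, for all $t$, the arc $\Gamma_t([s_0,s_0+n_0])$ has diameter at most $r/2$ and $\Gamma_t([s_0,\infty))$ lies in the $r$-neighbourhood of $J$. Suppose that all the arcs $\Gamma_t([s_0,s_0+kn_0])$ have diameter at most $r$. Their pullbacks $\Gamma_t([s_0+n_0,s_0+(k+1)n_0])$ then have diameter at most $r/2$, so the same bound $r$ holds for $k+1$. Hence every $\Gamma_t([s_0,\infty))$ lies in a member of $\DD$, and
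$$\diam\Gamma_t([s_0+n,\infty))\le\omega(pn).$$
So the loops $t\mapsto\Gamma_t(s)$ converge uniformly to a parametrization of $\partial B$, which is therefore locally connected. By pulling back, the boundaries of all the Fatou components are locally connected.

Cut the circle of prime ends of each periodic component into $M$ arcs, each of which is mapped into a member of $\DD$. Let $B'$ be a Fatou component, and let $n$ be the first time at which $f^n(B')$ is periodic. The degree of $f^n$ on $B'$ is at most $d^{2d-2}$. So the connected set $\partial B'$ is a union of at most $Md^{2d-2}$ sets of diameter at most $\omega(n)$. There are finitely many components $B'$ for each $n$, so their diameters tend to $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:stable}]
A structurally stable map has no indifferent cycle and is not a Latt\`es map. If it is not hyperbolic, its Julia set carries an invariant line field~\cite{MS}. So one of the two other assumptions of Theorem~\ref{t:yoccoz} fails.
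\end{proof}

\section{Appendix}

We prove Lemma~\ref{l:access}. The argument is the one used by Eremenko and Levin~\cite{EL} for the basin of infinity of a polynomial.

\begin{proof}[Proof of Lemma~\ref{l:access}]
We work in a linearizing coordinate, so that $x=0$ and $g(z)=\mu z$ with $|\mu|<1$. We scale it so that the assumptions hold on $\ol\D$, and so that $\ol\D$ contains neither the pole of $G$ nor the whole of $K$. Every circle $\{|z|=r\}$ with $r\le1$ then meets $K$. Fix $z_0\in X\cap\D$ and put $z_k=\mu^kz_0$. We have $z_k\in X$ and $G(z_k)\ge C^{-k}G(z_0)$. Let $X_k$ be the component of $X\cap\D$ that contains $z_k$.

If $X_k=X_{k+p}$ for some $k$ and $p\ge1$, join $z_k$ to $z_{k+p}$ by a path in $X_k$. The union of its images by the iterates of $g^p$ is the required curve.

Suppose on the contrary that the $X_k$ are pairwise distinct. Let $\theta_i(r)$ be the angular measure of $X_i\cap\{|z|=r\}$. The function $G$ is bounded on $X_i$ and tends to $0$ on $\partial X_i\cap\D$. By the Carleman--Tsuji estimate for harmonic measure~\cite[Theorem~III.67]{T}, there is $C_1$ such that, for large $i$,
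$$G(z_i)\le C_1\exp\Bigl(-\pi\int_{2|z_i|}^{1/2}\frac{dr}{r\,\theta_i(r)}\Bigr).$$
Fix $N$ with $|\mu|^{N/2}<1/C$. For the $N$ indices $k\le i<k+N$ we have $\sum\theta_i\le2\pi$, hence $\sum1/\theta_i\ge N^2/(2\pi)$. So for one of them
$$\pi\int_{2|z_k|}^{1/2}\frac{dr}{r\,\theta_i(r)}\ge\frac N2\log\frac1{4|z_k|}.$$
This gives $C^{-k-N}G(z_0)\le C_1(4|\mu|^k)^{N/2}$, which is false for large $k$.
\end{proof}

\end{document}
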